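# Single Commutators of Volume-Preserving Diffeomorphisms of Spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for $n\ge3$, every volume-preserving diffeomorphism of $S^n$ isotopic to the identity is the commutator of two such diffeomorphisms. The proof solves a conjugacy equation outside a small ball by means of a Rokhlin tower with connected levels. The remaining error is then cancelled exactly, using a family of balls that the two conjugate maps visit in different orders. This step requires a uniform bound for commutator length in a ball of finite volume, which we also prove. The restriction on the dimension is sharp.

## 1. Introduction and main result

Let $P$ be an $n$-manifold without boundary, with a volume form $\mu$. We write $G(P)$ for the group of endpoints of compactly supported smooth volume-preserving isotopies starting at the identity, and we put
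$$[a,b]=aba^{-1}b^{-1}.$$
By a theorem of Thurston, $G(P)$ is perfect when $n\ge3$ and $P$ is a sphere or an open ball; see [2, Chapter 5] and [17]. Each element is therefore a product of some number of commutators. We show that on the sphere this number can always be taken to be one.

**Theorem 1.1.** *Let $n\ge3$, and let $\mu$ be a volume form on $S^n$. For every $f\in G(S^n)$ there are $a,b\in G(S^n)$ such that*
$$f=[a,b].$$

The *commutator length* $\operatorname{cl}(g)$ is the least number of commutators with product $g$. The *commutator width* of a perfect group is the supremum of $\operatorname{cl}$. Thus $G(S^n)$ has commutator width one for $n\ge3$. In lower dimensions the statement fails: $G(S^1)$ is abelian, and $G(S^2)$ has infinite width by the work of Gambaudo and Ghys [11].

Burago, Ivanov, and Polterovich asked whether $G(S^n)$, $n\ge3$, carries an unbounded conjugation-invariant norm [5, §1.3.2]. Commutator length is the basic example of a conjugation-invariant norm, and the problem list [19] asks specifically whether it is bounded on $G(S^3)$. Theorem 1.1 determines this norm exactly in every dimension $n\ge3$. We know of no published finite bound for these groups.

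The property that every element is a commutator goes back to Ore [20] for alternating groups and to Gotô [12] for compact connected semisimple Lie groups. Tsuboi [23] proved it for $\operatorname{Homeo}_0(S^n)$. Without a volume constraint, finite bounds for diffeomorphism groups are proved in [5, 10, 22]. These arguments use contractions. With a volume constraint, displacement arguments apply in $\mathbb R^n$, where infinite volume is available [5, 15]. For Hamiltonian groups, Edtmair [8] bounds commutator length near the identity.

An element $f$ is a commutator precisely when $fb$ is conjugate to $b$ for some $b$. In finite volume both maps are recurrent, so a conjugacy cannot be propagated from a wandering fundamental domain. In the measurable category one uses Rokhlin towers instead, as in Fathi's work [9]. In the smooth category a tower leaves an error whose support has small volume but whose derivatives are uncontrolled. We must remove this error in finitely many steps.

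We first prove an auxiliary bound.

**Theorem 1.2.** *For $n\ge3$ there is $N=N(n)$ such that, for every closed $n$-ball $U$ with a volume form, each element of $G(\operatorname{int}U)$ is a product of $N$ commutators.*

We then construct an exterior solution and correct it exactly in a ball. Zeng [24] uses this division for the equation $[Y,Z]=X$ in vector fields. In our setting, $fb$ is chosen close to a periodic rotation. A tower for $b$ gives a conjugacy between $b$ and $fb$ outside a ball $U$ that depends only on the rotation. We can therefore arrange in advance that $b$ carries $U$ through $3N$ further balls, which $fb$ visits in a different order. A modification in these balls cancels any product of $N$ commutators in $U$.

Section 2 collects preliminary facts. Sections 3 and 4 prove Theorem 1.2. Section 5 positions the rotation relative to $f$, Section 6 constructs the exterior conjugacy, and Section 7 removes the error. Section 8 gives a consequence for flat bundles.

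From now on $n\ge3$, and all maps are $C^\infty$. A *ball* is a smoothly embedded closed $n$-ball. A *cap* of a ball $D$ is an embedded standard half-ball that meets $\partial D$ exactly in its flat face. Its other face is its *cutting disk*. Embeddings of compact pieces are understood to extend to neighborhoods, so corners may be rounded. Embeddings and diffeomorphisms between $n$-manifolds preserve orientation, and they preserve volume unless we call them *merely smooth*. We often use general position for arcs: a generic arc misses finitely many given arcs, and it misses its images under finitely many diffeomorphisms that have no fixed point on it.

By Moser's theorem we may take $\mu$ to be the round form of total volume one. The case $f=1$ is trivial. If $n=3$ and $f^2=1$, then $f$ is smoothly conjugate to an element of $SO(4)$, because smooth finite group actions on $S^3$ are conjugate to orthogonal ones [7]. The equivariant Moser theorem makes the conjugacy volume-preserving, and Gotô's theorem applies. We exclude these two cases below.

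## 2. Balls, towers, and small isotopies

We use Moser's theorem in the following form [1, 18]. On a connected manifold, possibly with boundary, two volume forms whose difference has compact support and integral zero are related by a compactly supported, merely smooth isotopy. The construction works with parameters and is equivariant for finite groups.

**Lemma 2.1 (Extension of embeddings).** *Let $P$ be connected and without boundary.*

*(a) A volume-preserving endpoint of a compactly supported, merely smooth isotopy belongs to $G(P)$.*

*(b) A finite disjoint union of balls of total volume less than $\mu(P)$ embeds in $P$. Any two such embeddings differ by an element of $G(P)$.*

*(c) If $P$ is an open cube or a sphere, $V\subset P$ is a ball, and $g\in G(P)$ is supported in $\operatorname{int}V$, then $g\in G(\operatorname{int}V)$.*

*(d) Let $D,D'$ be balls of equal volume, each containing a finite disjoint family of caps and interior balls. Diffeomorphisms between corresponding members of the two families, respecting their intersections with the boundaries, extend to a diffeomorphism $D\to D'$. Likewise, a diffeomorphism between interior balls of two caps of equal volume extends to the caps.*

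*Proof.* Part (a) is Moser's theorem with a parameter. For the existence statement in (b), take a merely smooth embedding. Extend the pushed-forward form to a volume form on $P$ whose difference from $\mu$ has compact support and integral zero, and apply Moser's theorem. For the remainder of (b) and for (d), the disk theorem for disks and half-disks gives a merely smooth extension. Correct it by Moser's theorem on the connected complement of the prescribed pieces.

For (c) in a cube, compress an isotopy of $g$ into $\operatorname{int}V$ by a merely smooth diffeomorphism fixing $\operatorname{supp}g$. For a sphere, use the splitting $\operatorname{Diff}^+(S^n)\simeq SO(n+1)\times\operatorname{Diff}(D^n\operatorname{rel}\partial)$. In both cases (a) finishes the proof. ∎

The next identity is a form of the rearrangement argument in [5, §2].

**Lemma 2.2 (Towers).** *Let $t\in G(P)$, and let $V$ be open with $V,tV,\dots,t^mV$ pairwise disjoint. For $g_0,\dots,g_m\in G(V)$, put*
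$$g=\langle g_0,\dots,g_m\rangle=\prod_i t^ig_it^{-i},\qquad \bar g=g_m\cdots g_0.$$
*If $h=\langle1,h_1,\dots,h_m\rangle$ with $h_i=g_m\cdots g_i$, then*
$$h(tg)h^{-1}=t\bar g,\qquad g\bar g^{-1}=t^{-1}[h^{-1},t\bar g]\,t. \tag{2.1}$$
*In particular, if $P$ is connected and $D\subset P$ is a ball with $(m+1)\mu(D)<\mu(P)$, then any product of $m$ commutators in $G(\operatorname{int}D)$ is a product of two commutators in $G(P)$.*

*Proof.* We have $ht=t\langle h_1,\dots,h_m,1\rangle$. Multiplying entry by entry gives the first identity, and the second follows. For the last assertion, Lemma 2.1(b) supplies $t$. If every $g_i$ is a commutator, then so is $g$, since its entries have disjoint supports. ∎

**Lemma 2.3 (Small isotopies).** *There is a constant $K$ such that the endpoint of every sufficiently $C^\infty$-small isotopy of $\mathbb R^n$ supported in $[0,1]^n$ is a product of $K$ commutators in $G((-1,2)^n)$.*

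*Proof.* The volume-preserving isotopies supported in $[0,1]^n$ form a Polish group. Let $I_m$ consist of those whose endpoint is a product of $m$ commutators of endpoints of isotopies supported in $[-1+1/m,2-1/m]^n$. The sets $I_m$ are analytic, and they cover the group by Thurston's theorem. One of them is therefore nonmeager and has the Baire property. By Pettis's theorem [14, Theorem 9.9], $I_m^{-1}I_m$ is a neighborhood of the identity. ∎

## 3. Diffeomorphisms with thin support

In this section and the next, $B=(0,1)^n$ and $G=G(B)$. Let $\Gamma$ be the universal cover of $SL_n(\mathbb R)$, which is a double cover. For $g\in G$, we denote by
$$Dg:B\longrightarrow\Gamma$$
the lift of the derivative that equals $1$ near $\partial B$. It satisfies the chain rule.

**Lemma 3.1 (Four factors).** *Let $X\subset B$ be a finite disjoint union of balls, and put $W=B\setminus X$. Suppose that $g\in G$ is the identity near $X$ and that $Dg=1$ on $X$. Then $g=e_1e_2e_3e_4$, where $e_i\in G(\operatorname{int}V_i)$ for balls $V_i\subset W$.*

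*Proof.* Restrict an isotopy of $g$ to a slight enlargement of $X$. This gives a loop of embeddings. The space of merely smooth embeddings is homotopy equivalent to the space of framed configurations in $B$. Ordered configuration spaces of $B$ are simply connected, so the condition $Dg=1$ makes the loop contractible. By isotopy extension, $g$ is the endpoint of a merely smooth isotopy compactly supported in $W$.

Join each component of $X$ to $\partial B$ by an arc, with the arcs pairwise disjoint. Call this system $\gamma$, and choose a second such system $\gamma'$ disjoint from it. Both $W\setminus\gamma$ and $W\setminus\gamma'$ are diffeomorphic, as smooth manifolds, to $\mathbb R^n$. We claim that
$$g=h_1\varphi_1\quad\text{near }\gamma, \tag{3.1}$$
where $h_t$ and $\varphi_t$ are merely smooth isotopies, each supported in the interior of a ball in $W$.

For $n\ge4$, the track of $\gamma$ generically misses $\gamma'$. Isotopy extension in $W\setminus\gamma'$ gives $\varphi_t$, and we take $h_t=1$.

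For $n=3$, we use the removal of crossings from [5, 22]; see also [10, §4.1]. A generic isotopy makes $\gamma$ cross $\gamma'$ finitely many times, transversally and at distinct times. Between crossings, the motion of a neighborhood of $\gamma$ extends to an isotopy compactly supported in $W\setminus\gamma'$. Each crossing can be undone by a finger move along a short arc joining the moving copy of $\gamma$ to $\gamma'$. Up to motions avoiding $\gamma'$, the result is unaffected by perturbing this arc or by shrinking the support of the move toward it.

Record such an arc after each crossing, and carry it along by the subsequent isotopies. By general position, the recorded arcs miss the arc along which the next crossing is made. That crossing can thus be made in a ball disjoint from them. At the end we have disjoint arcs. By induction, the simultaneous finger moves along them turn the germ of $g$ along $\gamma$ into one obtained by a motion avoiding $\gamma'$. These moves are supported in disjoint balls, which lie in one ball of $W$. This proves (3.1).

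We next restore the volume constraint. A compactly supported vector field along an embedded curve extends to a divergence-free field supported near the curve, smoothly in parameters. To obtain it, choose an $(n-2)$-form vanishing along the curve with the prescribed differential there, and cut it off. Hence there are volume-preserving isotopies $\varphi'_t,h'_t$, supported in the same balls, with $\varphi'_t=\varphi_t$ on $\gamma$ and $h'_t=h_t$ on $\varphi_1(\gamma)$.

The map $(h_1'\varphi_1')^{-1}h_1\varphi_1$ is joined to the identity by a merely smooth isotopy fixing $\gamma$ pointwise. Cut off its generating field outside thin disjoint tubes about compact subarcs of $\gamma$. The new endpoint $\rho$ equals $(h_1'\varphi_1')^{-1}g$ near $\gamma$, so it preserves volume there. Moser's theorem in the tubes with their cores removed makes $\rho$ volume-preserving everywhere. The tubes lie in one ball of $W$.

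Finally, $(h_1'\varphi_1'\rho)^{-1}g$ is compactly supported in $W\setminus\gamma$, hence in a ball of $W$. Lemma 2.1(c) applies to it. ∎

We organize the remaining estimates by using sequences. Let $\mathcal G$ be the group of sequences $g=(g_\nu)$ in $G$, where two sequences are identified if they eventually agree. A subset of $\mathcal G$ is *bounded* if there is one constant $K$ such that
$$\limsup_{\nu\to\infty}\operatorname{cl}(g_\nu)\le K$$
for all its members. The product of two bounded sets is bounded.

The letter $w$ will denote a word that is a product of commutators. If $\mathcal A$ is normal in a group $\mathcal H$, then
$$g_i\equiv g_i'\pmod{\mathcal A}\ \text{ for all }i\quad\Longrightarrow\quad w(g)\equiv w(g')\pmod{[\mathcal H,\mathcal A]}. \tag{3.2}$$

Let $\mathcal Z$ be the normal subgroup of sequences for which $g_\nu=\mathrm{id}$ and $Dg_\nu=1$ on open sets of measure tending to one.

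**Lemma 3.2 (Thin commutators).** *We have $[\mathcal G,\mathcal Z]=[\mathcal Z,\mathcal Z]$, and this group is bounded.*

*Proof.* An open set can be filled, up to arbitrarily small measure, by finitely many disjoint balls. By Lemma 3.1, $\mathcal Z$ is therefore generated by sequences $e$ with $e_\nu\in G(\operatorname{int}V_\nu)$ and $\mu(V_\nu)\to0$. For the first assertion it suffices to show that $heh^{-1}$ is conjugate to $e$ in $\mathcal Z$ for every $h\in\mathcal G$.

Fix a large index, and write $V=V_\nu$ and $V'=h_\nu V$. In $B\setminus(V\cup V')$ choose two disjoint finite families of disjoint balls, each of total volume greater than $\mu(V)$. Connect the first family by arcs avoiding $V$ and the second family. Connect the second by arcs avoiding $V'$, the first family, and its arcs. Small neighborhoods of these connected sets contain balls $V_1,V_2$ of volume $\mu(V)$.

Consecutive members of $V,V_1,V_2,V'$ are disjoint, so each consecutive pair lies in the interior of a ball of volume at most $3\mu(V)$. Applying Lemma 2.1(b) in these three balls gives a product that agrees with $h_\nu$ on $V$. These products form the required element of $\mathcal Z$.

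Now let $g$ be a product of $m$ commutators in $\mathcal Z$. Choose sets $W_\nu$ as in Lemma 3.1, valid for all $2m$ entries, with $\mu(W_\nu)\to0$. The entries lie in $G(W_\nu)$, and $g_\nu=e_1e_2e_3e_4$ as in that lemma. Decrease the volume form inside the omitted balls and apply Lemma 2.1(b). This gives an embedding $\kappa$ of $W_\nu$ into the interior of a ball in $B$ of volume at most $3\mu(W_\nu)$.

In that ball, $\kappa g_\nu\kappa^{-1}$ is a product of $m$ commutators. By Lemma 2.2 its length in $G$ is at most two for large $\nu$. Each $e_i$ is conjugate in $G$ to $\kappa e_i\kappa^{-1}$, by Lemma 2.1(b). Replacing one factor by a conjugate changes a product by one commutator. Hence $\operatorname{cl}(g_\nu)\le6$ for large $\nu$. ∎

## 4. A uniform bound in the ball

We use four further subgroups of $\mathcal G$.

- $\mathcal P$ consists of the sequences which, on open sets of measure tending to one, are locally translations by rational vectors and satisfy $Dg_\nu=1$.
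- $\mathcal T$ consists of those for which $Dg_\nu\to1$ in measure.
- $\mathcal N$ consists of the members of $\mathcal T$ for which also $g_\nu\to\mathrm{id}$ in measure.
- $\mathcal L$ consists of those for which $Dg_\nu$ converges in measure to a constant in $\Gamma$.

They are groups by the chain rule and invariance of measure, and each contains $\mathcal Z$. The constant sequences normalize $\mathcal N$, by uniform continuity of their derivatives.

A *grid* is a subdivision of $B$ into equal cubes, called cells. Fix a ball $Y$ inside one open cell and translate it to all the others. A *lift* of a permutation $\pi$ of the cells is an element $\hat\pi\in G$ which, near each copy of $Y$, is the translation prescribed by $\pi$ and has $D\hat\pi=1$.

Lifts exist by Lemma 2.1(b). If the lifted derivative on one copy is the nontrivial lift of the identity matrix, correct it by a full rotation of a slightly larger ball, cut off radially in a collar. If the relative volume of $Y$ tends to one, a sequence of lifts belongs to $\mathcal P$.

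Conversely, finitely many given elements of $\mathcal P$ are congruent modulo $\mathcal Z$ to such sequences on common grids. Indeed, retain finitely many translation vectors at each index, and take a sufficiently fine grid invariant under them. The maps then determine injections defined on a proportion $1-o(1)$ of the cells, and these extend to permutations.

**Lemma 4.1 (Permutations).** *The group $[\mathcal P,\mathcal P]$ is bounded.*

*Proof.* Consider $w(p)$ with $p_i\in\mathcal P$. At a fixed index, let $\pi_i$ be the corresponding permutations. By (3.2) and Lemma 3.2, it suffices to find lifts with $Y$ of arbitrarily large relative volume and $\operatorname{cl}(w(\hat\pi))\le9$.

The even permutation $w(\pi)$ is a commutator $[\pi',\pi'']$ in the symmetric group [20]. First choose all lifts for round balls concentric with the cells, and let $X$ be their union. Lemma 3.1 gives
$$w(\hat\pi)[\hat\pi',\hat\pi'']^{-1}=e_1e_2e_3e_4,\qquad e_i\in G(\operatorname{int}V_i),\quad V_i\subset B\setminus X.$$
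By Thurston's theorem, each $e_i$ has finite commutator length in $G(\operatorname{int}V_i)$.

For small $\delta>0$, choose a grid-periodic volume form $\omega$ with $\omega(B)=1$ and $\omega=\delta\mu$ outside $X$. Choose it invariant under reflection in the grid walls. Equivariant Moser gives a merely smooth diffeomorphism $\Psi$ with $\Psi^*\mu=\omega$. It is isotopic to the identity through maps that preserve the walls and commute with grid translations.

Every chosen lift preserves $\omega$. Its conjugate by $\Psi$ is therefore a lift of the same permutation for the balls $\Psi(X)$, whose total volume is at least $1-\delta$. The ball $\Psi(V_i)$ has volume at most $\delta$, while the commutator length of $\Psi e_i\Psi^{-1}$ in this ball is independent of $\delta$. For small $\delta$, Lemma 2.2 bounds its length in $G$ by two. The conjugated lifts have the required property. ∎

Given a sequence of grids, call $s\in\mathcal G$ *cellwise small* if $s_\nu$ is the endpoint of an isotopy with two properties. It is supported in the open cells whose closures miss $\partial B$. Its restrictions to these cells, dilated to unit size, tend uniformly to the constant isotopy in $C^\infty$.

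The cellwise small sequences form a subgroup of $\mathcal N$. This subgroup is bounded: divide the cells into $3^n$ classes with disjoint open triples and apply Lemma 2.3 to each class.

**Lemma 4.2 (Straightening).** *Given finitely many $g_i,u_j\in\mathcal T$, there are grids and sequences $s_i$ such that $g_is_i^{-1}\in\mathcal P$ and all $s_i$ and $u_js_iu_j^{-1}$ are cellwise small. The meshes may be taken to tend to zero.*

*Proof.* Include the identity among the $u_j$. Choose compact sets $K_\nu\subset B$ of measure tending to one, and numbers $\eta_\nu\to0$, such that all the lifted derivatives are $\eta_\nu$-close to $1$ near $K_\nu$. We suppress the index $\nu$ on maps.

Dilating a cell to unit size multiplies derivatives of order $r$ by the $(r-1)$st power of the mesh. We can therefore choose the grid so fine that the following holds for every cell $Q$ meeting $K_\nu$. On the doubled cell, in dilated coordinates, each $g_i$ and $u_j$ is within $O(\eta_\nu)$ of a translation in the $C^\nu$ norm. We also require $u_j(Q)$ to miss the cells touching $\partial B$.

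On such a doubled cell write $g_i=\tau\varphi$, where $\tau$ is a rational translation and $\varphi$ is close to the identity. Join the inclusion to $\varphi$ through embeddings close to the identity. To do so, first move to the affine part of $\varphi$ at the center $0$, and then use
$$y\longmapsto\varphi(0)+t^{-1}\bigl(\varphi(ty)-\varphi(0)\bigr).$$
Let $\xi_t$ be the generating field. The Poincaré homotopy formula gives $\iota_{\xi_t}\mu=d\beta_t$ near $Q$, where $\beta_t\to0$ in $C^\infty$, uniformly over the cells.

Let $\chi$ be a grid-periodic cutoff vanishing near the walls and equal to one at dilated distance at least $\delta_\nu$ from them. Replace $\beta_t$ by
$$\Bigl(\prod_j\chi\circ u_j\Bigr)\beta_t .$$
If $\delta_\nu\to0$ sufficiently slowly, these forms still tend to zero in $C^\infty$. Let $s_i$ be the endpoint of the resulting isotopy, extended by the identity on the other cells.

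This isotopy is supported away from the preimages of the walls under all $u_j$. Since the $u_j$ are close to translations on the relevant cells, all the stated conjugates are cellwise small. Moreover, $s_i=\varphi$ on an open subset of $Q$ of relative measure $1-o(1)$. On its image, $g_is_i^{-1}=\tau$. The lifted derivative there is close to $1$, hence equal to $1$. ∎

Put $\mathcal B=[\mathcal T,\mathcal T]$.

**Lemma 4.3 (Nearly trivial derivative).** *The group $\mathcal B$ is bounded, and*
$$\mathcal T=\mathcal B\,\mathcal Z,\qquad \mathcal N=[\mathcal N,\mathcal N]\,\mathcal Z. \tag{4.1}$$

*Proof.* Given $w(g)$ with $g_i\in\mathcal T$, apply Lemma 4.2 with the $u_j$ equal to the initial subwords of $w(g)$. Put $p_i=g_is_i^{-1}$. Then $w(p)w(g)^{-1}$ is a product of elements $u_js_i^{\pm1}u_j^{-1}$, so it is cellwise small. Lemma 4.1 now shows that $\mathcal B$ is bounded.

For (4.1), write $g=ps$ by Lemma 4.2. Modulo $\mathcal Z$, the sequence $p$ consists of lifts of permutations. Changing each permutation on two cells, we may assume it is even, and hence a commutator. Thus $p\in[\mathcal P,\mathcal P]\mathcal Z$.

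If $g\in\mathcal N$, then $p\in\mathcal N$. Choose coarse grids whose meshes tend to zero so slowly that $y$ and $p_\nu(y)$ lie in the same coarse cell outside a set of measure $o(1)$. On a sufficiently fine refinement, the approximating permutation can be chosen to preserve each coarse cell and to be even there. It is then a commutator of permutations preserving the coarse cells. Hence $p\in[\mathcal N,\mathcal N]\mathcal Z$.

It remains to treat $s$. Group all but a proportion $o(1)$ of its cells into rows of $m_\nu$ consecutive cells. Let $m_\nu\to\infty$ so slowly that the row lengths tend to zero and products of $m_\nu$ of the dilated isotopies still tend to the constant isotopy. Modulo $\mathcal Z$ we may discard the remaining cells. Let $t$ lift the cyclic shift of every row, using balls of relative volume tending to one that contain the supports of the isotopies.

Apply (2.1), with $V$ the union of the interiors of the first balls in the rows. Here $t,h\in\mathcal N$, and $\bar s\in\mathcal Z$ because $\mu(V)\le1/m_\nu$. Therefore $s\in[\mathcal N,\mathcal N]\mathcal Z$. ∎

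**Lemma 4.4 (Constant derivative).** *The limiting derivative $\mathcal L\to\Gamma$ is surjective. If $g\in[\mathcal L,\mathcal L]$, then the commutator length of $g^r$ in $\mathcal L/\mathcal B$ is $o(r)$.*

*Proof.* Fill most of $B$ by disjoint round balls. On each, perform a rotation along a given path in $SO(n)$, cut off radially near the boundary. This realizes every element of $\operatorname{Spin}(n)\subset\Gamma$. Using homothetic ellipsoids realizes all conjugates of $\operatorname{Spin}(n)$, and these generate $\Gamma$.

The kernel of $\mathcal L\to\Gamma$ is $\mathcal T$. By (4.1) and Lemma 3.2, $\mathcal L/\mathcal B$ is a central extension of $\Gamma$. Its commutator subgroup is consequently a perfect central extension of the abstract group $SL_n(\mathbb R)$.

By Steinberg's theorem [21, §§6–7], the kernel of the universal central extension of $SL_n(\mathbb R)$, $n\ge3$, is generated by Steinberg symbols. Each symbol is a commutator $[u,v]$. Since it is central, $[u,v]^r=[u^r,v]$, so every homogeneous quasimorphism vanishes on it. Such a quasimorphism therefore descends to $SL_n(\mathbb R)$. It vanishes there, because every matrix is a product of a bounded number of elementary matrices, each of which is a commutator.

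Thus the commutator subgroup of $\mathcal L/\mathcal B$ has no nonzero homogeneous quasimorphism. By Bavard's duality theorem [3], its stable commutator length vanishes. ∎

*Proof of Theorem 1.2.* After scaling the volume, $\operatorname{int}U$ is diffeomorphic to $B$ [13]. Let $f\in G$, and write $f=w(a)$ with $a_i\in G$, by Thurston's theorem. We shall construct sequences $a_i'$ such that
$$a_i'a_i^{-1}\in\mathcal N,\qquad w(a')\in[\mathcal P,\mathcal P]\,z,\qquad \operatorname{cl}(z_\nu)\le3. \tag{4.2}$$
This suffices. By (4.1) and Lemma 3.2, we have $[G\mathcal N,\mathcal N]=[\mathcal N,\mathcal N]\subset\mathcal B$. Hence (3.2) places the constant sequence $f$ in $\mathcal Bz$, and Lemma 4.3 bounds $\operatorname{cl}(f)$ independently of $f$.

Fix $\nu$, and take the grid of mesh $1/\nu$. As in Lax's approximation theorem [16], Hall's marriage theorem gives permutations $\pi_i$ with $a_i(Q)\cap\pi_i(Q)\ne\varnothing$ for every cell $Q$. Choose $\ell_{i,Q}\in\mathcal L$ whose limiting derivative is the value of $Da_i$ at the center of $Q$. In the wreath product of $\mathcal L$ with the permutation group of the cells, write
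$$w\bigl(\pi_i\cdot(\ell_{i,Q})_Q\bigr)=w(\pi)\cdot(g_Q)_Q .$$
In a fixed order, the product $g=\prod_Qg_Q$ lies in $[\mathcal L,\mathcal L]$, since every $\ell_{i,Q}$ has exponent sum zero in it.

By Lemmas 4.3 and 4.4, there is an integer $r$ such that $\operatorname{cl}(g_j^{\,r^n})<r^n$ for all large indices $j$. Fix such a $j$, so large that the $j$th term of each $\ell_{i,Q}$ has derivative within $1/\nu$ of its limit outside a set of measure $1/\nu$. Choose a ball $Y\subset B$ of volume greater than $1-1/\nu$ such that $G(\operatorname{int}Y)$ contains these terms and the entries of a shortest commutator expression for $g_j^{\,r^n}$.

Subdivide each $Q$ into $r^n$ equal cubes. Let $\lambda_i$ act on each of them by a rescaled copy of the $j$th term of $\ell_{i,Q}$. The translations defining $\pi_i$ permute the small cubes. Lift this permutation using the copies of $Y$, and put
$$a'_{i,\nu}=\hat\pi_i\lambda_i .$$
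Then $a'_{i,\nu}\to a_i$ and $Da'_{i,\nu}\to Da_i$ in measure, which is the first condition in (4.2).

We have $w(a'_\nu)=w(\hat\pi)z_\nu$, where $z_\nu$ acts on each small cube in $Q$ by a copy of the $j$th term of $g_Q$. Arrange all copies of $Y$ in one tower, ordered so that the product of the entries is $g_j^{\,r^n}$. By (2.1), $z_\nu$ differs by one commutator from a copy of this product in a single ball of volume less than $r^{-n}$. By Lemma 2.2, that copy has length at most two. This proves (4.2). ∎

## 5. Preparing an invariant ball

Write $S=S^n\subset\mathbb C\times\mathbb R^{n-1}$, with coordinates $(z,y)$. The *axis* is $\{z=0\}$. A *lune* is a set on which $z\ne0$ and $\arg z$ ranges over an open interval. A *polar ball* is a round ball centered at one fixed point of the axis.

Fix $f\in G(S)$, excluding the two cases treated in Section 1. Let $N$ be given by Theorem 1.2, and put $m=3N$. Let $\sigma$ be the involution of $\{1,\dots,m\}$ that exchanges $3i-2$ with $3i-1$ and fixes $3i$, for $1\le i\le N$.

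Choose a component $M_f$ of $S\setminus\operatorname{Fix}(f)$. If $f^2\ne1$, choose it to contain a point moved by $f^2$. An orientation-preserving homeomorphism of a connected oriented manifold preserves every component of the complement of its fixed set [4]. Thus $fM_f=M_f$.

Choose small balls $O_0,O_1,O_2\subset M_f$ with the following property. For $|i|,|j|\le2$, the balls $f^iO_s$ and $f^jO_t$ are disjoint unless $s=t$ and $f^{i-j}$ is the identity on $O_s$. It suffices to center them at points with disjoint orbit segments, off the frontiers of $\operatorname{Fix}(f^i)$ for $i\le4$. If $f^2\ne1$, we also require $f^2O_0\cap O_0=\varnothing$.

We now construct a rotation. Put $\delta=1/(4m+14)$, and let $V$ be the lune $|\arg z|<\delta/2$. Choose a polar ball $\Omega$ with
$$\mu(\Omega)<\min\{1/10,\mu(O_0),\mu(O_1),\mu(O_2)\},$$
and a ball $C\subset V\cap\operatorname{int}\Omega$. Choose polar balls $\Omega_2\subsetneq\Omega_1\subsetneq\Omega$ with $C\subset\operatorname{int}\Omega_2$ and $\mu(\Omega_1\setminus\Omega_2)<\mu(C)/10$.

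Take a large prime $k$ with $1/k<\mu(C)/10$, and an angle $\beta\in(2\pi/k)\mathbb Z$ with $\delta<3\beta-2\pi<2\delta$. The rotation
$$R(z,y)=(e^{i\beta}z,y)$$
has order $k$. Divide $S$ into $k$ congruent lunes $\Sigma_j=R^j\Sigma_0$, numbered so that $\Sigma_{k-1}\subset V$. Let $Z$ be the smallest lune bounded by their walls that contains $\{|\arg z|<\pi/6\}$. Then:

- $Z,RZ,R^2Z$ are pairwise disjoint;
- $R^{3i}V\subset Z$ for $|i|\le m+3$;
- the lunes $R^jV$, $|j|\le3m+9$, are pairwise disjoint.

Next we define the ball that will contain the error. Choose a ball $L'\subset\Sigma_0\setminus\Omega_1$ with
$$k\mu(L')>1-\mu(\Omega_1)-\mu(C)/10.$$
Join it to $\partial\Omega_2$ by an arc in $\Sigma_0$ crossing $\partial\Omega_1$ once, transversally. Let $L\subset\Sigma_0$ be a thin regular neighborhood of this ball and arc. The sphere $\partial\Omega_1$ cuts $L$ into two caps along a disk.

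Thicken the arc to a tube in $\operatorname{int}L$. Using its rotated copies, form the boundary connected sum $Q$ of $\Omega_2$ with all the balls $R^jL'$. Let $Q_-$ be the same sum with the summand $j=k-1$ omitted. The complements
$$H=S\setminus\operatorname{int}Q,\qquad U_1=S\setminus\operatorname{int}Q_-$$
are balls. We have $RH=H\subset U_1$, $U_1\setminus H\subset\Sigma_{k-1}$, and $\mu(U_1)<3\mu(C)/10$. Choose a ball $U\subset\operatorname{int}U_1$ so large that
$$S\setminus\operatorname{int}U\subset\operatorname{int}\Omega_1\cup\bigcup_{j=0}^{k-2}R^j(\operatorname{int}L). \tag{5.1}$$
Finally, choose a ball $C_0\subset\operatorname{int}C$ with $\mu(C_0)=\mu(U)$, and put $C_i=R^{3i}C_0$ for $1\le i\le m$.

**Proposition 5.1 (Invariant ball).** *Let $\eta>0$. After replacing $f$ by a conjugate in $G(S)$, there are a ball $E\supset U_1$, containing $C_1,\dots,C_m$ in its interior, and a diffeomorphism $\theta:E\to\Omega$ with the following properties.*

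*(i) $f^{-1}R=\theta^{-1}R\theta$ on $E$.*

*(ii) $\theta(U)=C_0$, and $\theta=R^{3(\sigma(i)-i)}$ on $C_i$ for $1\le i\le m$.*

*(iii) The set $\Lambda$ of points outside $E$ whose entire $f^{-1}R$-orbit lies in $\Omega$ has volume less than $4\eta$.*

*Proof.* Attach a short thin tube to $U_1$ along a disk of $\partial U_1\cap\operatorname{int}Q$, leaving its other end free. Take the tube in $\Sigma_{k-1}\cap\Omega_2$, disjoint from all rotated copies of $C$. Call the result $A$, and arrange that $\mu(A)<\mu(C)/3$. The free end will be the cutting disk of $A$. We have $A\cap RA=H$, and $K=A\cup RA$ is a ball with corners. The open set
$$Z'=(Z\cap\operatorname{int}Q_-)\setminus A$$
is connected, contains $C_1,\dots,C_m$, and has volume greater than $1/8$.

*Step 1: the ball $E$.* Suppose first that $f^2\ne1$. Choose a ball $F\subset Z'$ containing $C_1,\dots,C_m$ in its interior, and continue the free tube of $A$ to $F$ within $Z'$. Choose the volume of $F$ so that the resulting ball $E$ has volume $\mu(\Omega)$. Since $E\setminus H\subset Z$, we have $E\cap RE=H$, and $E\cup RE$ is a ball.

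If $f^2=1$, so that $n\ge4$, we add two more caps. Choose an embedding $\kappa:K\to R^{3m+7}(\operatorname{int}C)$, and put
$$A_+=\kappa(RA),\qquad A_-=R^{-1}\kappa(A)\subset Z'.$$
Choose an arc $\gamma\subset\operatorname{int}Q$ from the cutting disk of $A_+$ to a point of $Z'$. Apart from its initial point, it should avoid $R^iA$, $R^i\kappa(K)$, and all $R^iC_j$, for $|i|\le2$. By general position it also misses $R\gamma$ and $R^2\gamma$.

Remove the sets $R^i(\kappa(K)\cup\gamma)$, $|i|\le2$, from $Z'$. The remaining set is connected and has volume greater than $\mu(\Omega)$. Within it choose $F$ as before, and connect $F$ by disjoint tubes to the cutting disks of $A$ and $A_-$ and to the end of $\gamma$. Thicken $\gamma$ to a sufficiently thin tube. Adjusting $F$, we obtain a ball $E$ of volume $\mu(\Omega)$ with caps $A,A_+,A_-$. In this case
$$E\cap RE=H\cup\kappa(H),\qquad E\cup RE\cong S^1\times D^{n-1}.$$
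The core circle runs through the tube around $\gamma$. It does not run through the tube around $R\gamma$, which leads only to $RA_+$.

In both cases, the set $\Phi=E\setminus H$ satisfies
$$\Phi\cap R^2\Phi=\varnothing. \tag{5.2}$$

*Step 2: the map $\theta$.* Choose a cap of $\Omega$ that lies in $V$, contains $C_0$ in its interior, and has volume $\mu(A)$. By Lemma 2.1(d), map $A$ onto this cap so that $U$ goes to $C_0$. On $C_1,\dots,C_m$ prescribe $\theta$ by (ii). If $f^2=1$, also prescribe
$$\theta(\kappa Rp)=R\theta(p),\qquad \theta(R^{-1}\kappa p)=R^{-1}\theta(p)\qquad(p\in A). \tag{5.3}$$
The prescribed images lie in distinct lunes $R^jV$. Lemma 2.1(d) extends these data to $\theta:E\to\Omega$.

*Step 3: a ball adapted to $f$.* Choose an embedding $\varphi_0:K\to\operatorname{int}O_0$, and put
$$A_1=\varphi_0(A),\qquad A_2=f^{-1}\varphi_0(RA).$$
Join their cutting disks to $O_1$ by two disjoint arcs in $M_f$. Apart from their endpoints, the arcs should avoid $f^i\varphi_0(K)$, $f^iO_1$, and $f^iO_2$ for $|i|\le2$. This is possible because any two of these balls are equal or disjoint. Since $f$ has no fixed point in $M_f$, we may also make the union of the arcs disjoint from its image under $f$.

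Thicken the arcs, and continue them to a ball of suitable volume inside $O_1$. We obtain a ball $E'$ of volume $\mu(\Omega)$ with caps $A_1,A_2$. For sufficiently thin tubes,
$$E'\cap fE'=\begin{cases}\varphi_0(H),&f^2\ne1,\\ \varphi_0(H)\cup f\varphi_0(H),&f^2=1,\end{cases} \tag{5.4}$$
and $E'\cup fE'$ misses $f^{-1}O_2\cup O_2\cup fO_2$. By Lemma 2.1(d), there is a diffeomorphism $J:\Omega\to E'$ with
$$J\theta(p)=\varphi_0(p),\qquad JR\theta(p)=f^{-1}\varphi_0(Rp)\qquad(p\in A).$$

*Step 4: the conjugation.* Define
$$\varphi=J\theta\ \text{ on }E,\qquad \varphi=fJR\theta R^{-1}\ \text{ on }RE.$$
The first formula equals $\varphi_0$ on $A$, and the second equals $\varphi_0$ on $RA$. If $f^2=1$, then (5.3) shows in the same way that $\varphi\kappa=f\varphi_0$ on $K$. Thus the formulas fit together smoothly. By (5.4), they define an embedding of $E\cup RE$. It satisfies
$$f^{-1}\varphi R=\varphi\,\theta^{-1}R\theta\quad\text{on }E. \tag{5.5}$$

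If $f^2\ne1$, Lemma 2.1(b) extends $\varphi$ to an element of $G(S)$.

If $f^2=1$, we use that embedded circles in $S^n$ are isotopic for $n\ge4$. After the core circles are matched, the only obstruction to a merely smooth ambient isotopy from the inclusion to $\varphi$ is the difference of framings in $\pi_1SO(n-1)=\mathbb Z/2$. If it is nonzero, precompose $\theta$ with a full twist of the tube around $\gamma$. This retains all prescribed values of $\theta$. It twists $\varphi$ along $\gamma$ and along $R\gamma$, so it changes the framing of the core exactly once. Hence $\varphi$ extends by an ambient isotopy. Moser's theorem on the connected complement gives an extension in $G(S)$.

Choose finitely many disjoint balls filling $\operatorname{int}\Omega\setminus(E\cup RE)$ up to a set of volume less than $\eta$. Applying Lemma 2.1(b) in $S\setminus(E'\cup fE')$, we may assume that $\varphi$ sends them into $O_2$. Now replace $f$ by $\varphi^{-1}f\varphi$. Equation (5.5) becomes (i).

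*Step 5: the trapped set.* Put $O=\varphi^{-1}(O_2)$. Then
$$\Omega\subset E\cup RE\cup O\cup\Delta,\qquad \mu(\Delta)<\eta,$$
and both $fO$ and $f^{-1}O$ miss $E\cup RE\cup O$. Consequently, if $q$ and $fq$ lie in $\Omega\setminus\Delta$, both lie in $E\cup RE$.

Write $b_0=f^{-1}R$, and let $p\in\Lambda$. The four points
$$p,\qquad fp=Rb_0^{-1}p,\qquad b_0p,\qquad fb_0p=Rp$$
lie in $\Omega$. Suppose that none lies in $\Delta$. Then $p,Rp\in E\cup RE$. Since $p\notin E$, it follows that $p\in R\Phi$ and $Rp\in\Phi$, contrary to (5.2). Thus $\Lambda$ is covered by four sets of volume $\mu(\Delta)$, which proves (iii). ∎

## 6. A conjugacy outside a small ball

Since $L$ is a compact subset of the open lune $\Sigma_0$, we can choose $\eta>0$ with
$$k\mu(L\setminus\Omega_1)<1-\mu(\Omega_1)-6\eta. \tag{6.1}$$
Apply Proposition 5.1 with this $\eta$.

**Proposition 6.1 (Exterior conjugacy).** *There are $a,b\in G(S)$ and $e\in G(\operatorname{int}U)$ such that*
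$$b=\theta^{-1}R\theta\ \text{ on }E,\qquad a=\theta^{-1}\ \text{ on }\Omega_1,\qquad a^{-1}ba=fbe.$$

*Proof.* Put $P=S\setminus(\Omega\cup E)$. For a diffeomorphism $u$ equal to the identity on $\Omega\cup E$, write
$$x=Ru,\qquad b=f^{-1}x.$$
Then $x=R$ on $\Omega$, and $b$ has the required form on $E$.

For a residual set of such $u$, the map $b$ has only countably many periodic points in $P$. To see this, fix $q\ge1$ and a small coordinate ball $D\subset P$. Consider the open set of $u$ for which $D,bD,\dots,b^{q-1}D$ are disjoint. Precomposing $u$ with a small translation, cut off just outside $D$, precomposes $b^q|_D$ with that translation. By Sard's theorem, nondegeneracy of the fixed points of $b^q$ in $D$ is an open and dense condition within this set. Taking countably many pairs $(q,D)$ proves the assertion.

Choose such a $u$ close to the identity. Then $x,b\in G(S)$, the balls $L_j=x^jL$, $0\le j<k$, are pairwise disjoint, and (5.1) holds with $L_j$ in place of $R^jL$.

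We shall construct a matching tower for $b$. The ball $E_1=\theta^{-1}(\Omega_1)$ is $b$-invariant. Consider the open set of points of $S\setminus E_1$ that are not periodic with period less than $k$. Let $M$ be its component containing
$$\theta^{-1}\bigl(\Omega\setminus(\Omega_1\cup\text{axis})\bigr).$$
The displayed set is connected and invariant, and its points have period exactly $k$. Hence $M$ is invariant.

Every nonperiodic point of $P$ belongs to $M$. Indeed, $S\setminus\Omega$ is connected and meets $E$. Within it, join the point to $E$ by a path avoiding both the countably many periodic points in $P$ and the set $\theta^{-1}(\text{axis}\cap\partial\Omega)$. Stop the path when it first meets $E$.

Every orbit outside $E\cup\Lambda$ meets $P$. Thus, up to a null set, $b$ is aperiodic on the invariant set $S\setminus(E\cup\Lambda)$, and this set lies in $M$. Rokhlin's lemma gives a measurable tower of height $k$ that fills it up to arbitrarily small measure. The shell $E\setminus E_1$ is, up to a null set, an exact tower of height $k$.

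Combine these two towers, and approximate the base from inside by a compact subset of $M$. A small neighborhood of that subset still has $k$ disjoint iterates. Inside it we find a finite disjoint union of balls $X\subset M$ such that
$$X,bX,\dots,b^{k-1}X\text{ are pairwise disjoint},\qquad k\mu(X)>1-\mu(\Omega_1)-5\eta.$$

We next make the base connected. Let $d=\theta^{-1}(L\cap\partial\Omega_1)$. This disk in $\partial E_1$ has $k$ disjoint iterates. Choose an arc $\lambda$ that starts on $d$, otherwise lies in $M$, and visits the interior of every component of $X$. By general position, it is disjoint from
$$\lambda^*=\bigcup_{0<|i|<k}b^i\lambda.$$

Removing the finite union of arcs $\lambda^*$ does not disconnect an open ball. In each component of $\operatorname{int}X\setminus\lambda^*$, choose a compact connected set of nearly full measure that meets $\lambda$. The union of these sets with $d$ and $\lambda$ is compact and connected, and it has $k$ disjoint iterates. It therefore has a connected relatively open neighborhood $Y$ in $S\setminus\operatorname{int}E_1$ such that $Y,bY,\dots,b^{k-1}Y$ are disjoint. By (6.1), we can arrange that
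$$\mu(Y)>\mu(L\setminus\Omega_1).$$

There is now an embedding $\iota:L\to S$ equal to $\theta^{-1}$ near $L\cap\Omega_1$, with $\iota(L\setminus\Omega_1)\subset Y\setminus E_1$. To construct it, first squeeze the outer cap of $L$ toward its cutting disk and apply $\theta^{-1}$. This gives a merely smooth embedding. By the volume inequality, its pushed-forward form extends to a volume form on $Y$ of total volume $\mu(Y)$, equal to $\mu$ off a compact subset of $Y\setminus E_1$. Moser's theorem in $Y\setminus E_1$ supplies the correction.

On the ball with corners $\Omega_1\cup L_0\cup\dots\cup L_{k-1}$, define
$$a=\theta^{-1}\ \text{ on }\Omega_1,\qquad a=b^j\iota x^{-j}\ \text{ on }L_j.$$
The formulas agree near their overlaps. They define an embedding because the sets $b^jY$ are disjoint. Extend it to $a\in G(S)$ by Lemma 2.1(b).

We have $ax=ba$ on $\Omega_1\cup L_0\cup\dots\cup L_{k-2}$. By the perturbed form of (5.1), the map $e=x^{-1}a^{-1}ba$ is supported in $\operatorname{int}U$. Lemma 2.1(c) gives $e\in G(\operatorname{int}U)$. Since $x=fb$, the proposition follows. ∎

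## 7. Completion of the proof by reordering a tower

*Proof of Theorem 1.1.* A conjugate of a commutator is a commutator, so we may work with the map $f$ of Proposition 5.1. Take $a,b,e$ from Proposition 6.1, and put
$$e_0=\theta e\theta^{-1}\in G(\operatorname{int}C_0).$$
By Theorem 1.2, there are $u_i,v_i\in G(\operatorname{int}C_0)$ with
$$e_0^{-1}=[u_N^{-1},v_N^{-1}]\cdots[u_1^{-1},v_1^{-1}].$$
Define
$$g_{3i-2}=u_i,\qquad g_{3i-1}=v_i,\qquad g_{3i}=(v_iu_i)^{-1}.$$
Then $g_{3i}g_{3i-1}g_{3i-2}=1$, whereas $g_{3i}g_{3i-2}g_{3i-1}=[u_i^{-1},v_i^{-1}]$. Hence
$$g_m\cdots g_1=1,\qquad g_{\sigma(m)}\cdots g_{\sigma(1)}\,e_0=1. \tag{7.1}$$

Set
$$c=\prod_{i=1}^mR^{3i}g_iR^{-3i}.$$
This map is supported in $C_1\cup\dots\cup C_m$, which lies in both $E$ and $\Omega_1$. By Proposition 5.1(ii),
$$\theta(ec)\theta^{-1}=e_0\prod_{i=1}^mR^{3i}g_{\sigma(i)}R^{-3i}.$$

Apply Lemma 2.2 to the tower $R^j(\operatorname{int}C_0)$, $0\le j\le3m$. By (7.1), both $Rc$ and $R\,\theta(ec)\theta^{-1}$ are conjugate to $R$ by elements of $G(\operatorname{int}\Omega)$. Transport these conjugacies to $E$ by $\theta^{-1}$, and extend them by the identity. Since $b=\theta^{-1}R\theta$ on $E$, both
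$$b\,\theta^{-1}c\,\theta\qquad\text{and}\qquad b'=bec$$
are conjugate to $b$ in $G(S)$.

On the other hand, $a=\theta^{-1}$ on $\Omega_1$, so
$$fb'=(fbe)c=a^{-1}bac=a^{-1}\bigl(b\,\theta^{-1}c\,\theta\bigr)a.$$
Thus $fb'$ is also conjugate to $b$. There is therefore $a'\in G(S)$ with $fb'=a'b'a'^{-1}$, that is, $f=[a',b']$. ∎

## 8. A consequence for flat sphere bundles

Let $\operatorname{Diff}(S^n,\mu)$ be the group of all diffeomorphisms preserving the form $\mu$. A flat volume-preserving $S^n$-bundle over a connected surface is specified by a homomorphism from its fundamental group to this group.

**Corollary 8.1.** *Let $n\ge3$. A flat volume-preserving $S^n$-bundle over the circle extends to such a bundle over the torus with one boundary component if and only if its monodromy is smoothly isotopic to the identity. For $n=3$, it always extends.*

*Proof.* The fundamental group of the surface is free on two generators, and the boundary represents their commutator. The bundle therefore extends exactly when its monodromy is a commutator in $\operatorname{Diff}(S^n,\mu)$. Sufficiency follows from Lemma 2.1(a) and Theorem 1.1. For necessity, $\pi_0\operatorname{Diff}^+(S^n)$ is abelian, since any two classes have representatives supported in disjoint balls. For $n=3$ this group is trivial by Cerf's theorem [6]. ∎

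**Remark 8.2.** The constant $N$ comes from a category argument and is not explicit. It determines only the number of balls $C_i$. The proof gives no continuous dependence of the two factors on $f$, and it does not determine the exact commutator width of the compactly supported group of a ball.

## References

1. A. Banyaga, *Formes-volume sur les variétés à bord*, Enseign. Math. 20 (1974).
2. A. Banyaga, *The Structure of Classical Diffeomorphism Groups*, Kluwer, 1997.
3. C. Bavard, *Longueur stable des commutateurs*, Enseign. Math. 37 (1991).
4. M. Brown and J. M. Kister, *Invariance of complementary domains of a fixed point set*, Proc. Amer. Math. Soc. 91 (1984).
5. D. Burago, S. Ivanov, and L. Polterovich, *Conjugation-invariant norms on groups of geometric origin*, Adv. Stud. Pure Math. 52 (2008); arXiv:0710.1412.
6. J. Cerf, *Sur les difféomorphismes de la sphère de dimension trois* ($\Gamma_4=0$), Lecture Notes in Math. 53, Springer, 1968.
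7. J. Dinkelbach and B. Leeb, *Equivariant Ricci flow with surgery and applications to finite group actions on geometric 3-manifolds*, Geom. Topol. 13 (2009).
8. O. Edtmair, *Smooth perfectness of Hamiltonian diffeomorphism groups*, arXiv:2509.16327.
9. A. Fathi, *Le groupe des transformations de $[0,1]$ qui préservent la mesure de Lebesgue est un groupe simple*, Israel J. Math. 29 (1978).
10. K. Fukui, T. Rybicki, and T. Yagasaki, *The uniform perfectness of diffeomorphism groups of open manifolds*, arXiv:1905.07664.
11. J.-M. Gambaudo and É. Ghys, *Commutators and diffeomorphisms of surfaces*, Ergodic Theory Dynam. Systems 24 (2004).
12. M. Gotô, *A theorem on compact semi-simple groups*, J. Math. Soc. Japan 1 (1949).
13. R. E. Greene and K. Shiohama, *Diffeomorphisms and volume-preserving embeddings of noncompact manifolds*, Trans. Amer. Math. Soc. 255 (1979).
14. A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.
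15. D. Kotschick, *Stable length in stable groups*, Adv. Stud. Pure Math. 52 (2008); arXiv:0806.2771.
16. P. D. Lax, *Approximation of measure preserving transformations*, Comm. Pure Appl. Math. 24 (1971).
17. D. McDuff, *On the group of volume-preserving diffeomorphisms of $\mathbb R^n$*, Trans. Amer. Math. Soc. 261 (1980).
18. J. Moser, *On the volume elements on a manifold*, Trans. Amer. Math. Soc. 120 (1965).
19. S. Nariman and M. Yazdi, *Problem list on foliations and diffeomorphism groups*, arXiv:2503.18274.
20. O. Ore, *Some remarks on commutators*, Proc. Amer. Math. Soc. 2 (1951).
21. R. Steinberg, *Lectures on Chevalley Groups*, Yale University, 1968.
22. T. Tsuboi, *On the uniform perfectness of diffeomorphism groups*, Adv. Stud. Pure Math. 52 (2008).
23. T. Tsuboi, *Homeomorphism groups of commutator width one*, Proc. Amer. Math. Soc. 141 (2013).
24. Z. Zeng, *Single Lie brackets on closed manifolds*, arXiv:2609.05958.
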